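\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}_n(\mathbb{C})}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{thm}{Theorem}

\title{Fatou--Bieberbach Domains in the Torus $(\mathbb{C}^*)^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an injective holomorphic map from $\C^n$ into $(\C^*)^n$ for every $n\geq 3$. Thus a Fatou--Bieberbach domain in $\C^n$, and even its closure, can omit all $n$ coordinate hyperplanes. More generally, for $n\geq 3$ the quotient of $\C^n$ by a discrete subgroup of rank at most $2n-3$ contains a Fatou--Bieberbach domain. In dimension two we obtain a locally biholomorphic map $\C^2\to(\C^*)^2$ which takes no value more than twice.
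\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \textit{Fatou--Bieberbach domain} in an $n$-dimensional complex manifold $X$ is an open subset biholomorphic to $\C^n$. The main general source of such domains is Varolin's \textit{density property} \cite{Var1}, which grew out of the work of Anders\'en and Lempert \cite{AL}. It asks that every holomorphic vector field on a Stein manifold be a limit of Lie combinations of complete ones. If it holds, then every point lies in a Fatou--Bieberbach domain \cite{Var2}. A survey of this theory and its open problems is given in \cite{FK}.

The criterion of Kaliman and Kutzschebauch, which was generalized by Andrist, Freudenburg, Huang, Kutzschebauch and Schott \cite{AFHKS}, has established the density property for many manifolds. In particular it holds for the connected affine homogeneous spaces of linear algebraic groups of dimension at least two, with the possible exception of one family, the tori $(\C^*)^n$ \cite{KK}. For the tori even the existence of a Fatou--Bieberbach domain has been a long-standing problem:
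\begin{quote}
\textit{Is there an injective holomorphic map $\C^n\to(\C^*)^n$? Equivalently, can a Fatou--Bieberbach domain in $\C^n$ omit all $n$ coordinate hyperplanes?}
\end{quote}
Rosay and Rudin \cite{RR} asked this for $n=2$. To our knowledge it has been open in every dimension $n\geq 2$.

One can omit $n-1$ coordinate hyperplanes, because $(\C^*)^{n-1}\times\C$ has the density property, see \cite{Var1} or \cite[Theorem 3]{AFHKS}. Domains in $\C^2$ which omit one line were studied by Nishimura \cite{Nis} and by Buzzard and Hubbard \cite{BH}. The non-Runge domains of Wold \cite{Wold} and of Huang, Kutzschebauch and Rong \cite{HKR} are also constructed by means of the density property. The recent characterization of Oka manifolds by dominating entire maps \cite{ADGWX} does not address injectivity; for the torus, the exponential map is such a map.

In this article we answer the question in the affirmative in all dimensions $n\geq 3$. Let
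\[ \omega=\frac{dz_1\wedge\dots\wedge dz_n}{z_1\cdots z_n} \]
denote the Haar form of $(\C^*)^n$.

\begin{thm}\label{thm:torus}
For every $n\geq 3$ there is an injective holomorphic map $F\colon\C^n\to(\C^*)^n$. It can be chosen such that $F^*\omega=dz_1\wedge\dots\wedge dz_n$ and such that the closure of $F(\C^n)$ in $\C^n$ is disjoint from the coordinate hyperplanes.
\end{thm}

No further hyperplane can be omitted, by Borel's theorem. We shall deduce a complete description of the hyperplane complements in $\PP^n$, $n\geq3$, which contain a Fatou--Bieberbach domain (Corollary \ref{cor:hyperplanes}).

The torus is the quotient of $\C^n$ by a discrete subgroup of rank $n$. The proof uses little else about it.

\begin{thm}\label{thm:quotient}
Let $n\geq 3$ and let $\Lambda\subset\C^n$ be a discrete subgroup of rank at most $2n-3$. Then $\C^n/\Lambda$ contains a Fatou--Bieberbach domain.
\end{thm}

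Some bound on the rank is needed, since the conclusion is false for rank $2n$. Note that the inequality $n\leq 2n-3$ holds exactly when $n\geq 3$.

We do not use automorphisms of the quotient. Instead we look for a Fatou--Bieberbach domain in $\C^n$ which is disjoint from its translates by $\Lambda\setminus\{0\}$. This is a condition on its set of differences. We call a closed set $T\subset\C^n$ \textit{$\alpha$-sparse} if the part of
\[ T-T=\{p-q: p,q\in T\} \]
in the ball of radius $R$ has volume $O(R^\alpha)$. An averaging argument shows that a suitable linear image of an $\alpha$-sparse set injects into $\C^n/\Lambda$ whenever the rank of $\Lambda$ is less than $2n-\alpha$. The main point is therefore the following.

\begin{thm}\label{thm:sparse}
Let $n\geq 3$ and $\varepsilon>0$. There is a Fatou--Bieberbach domain in $\C^n$ whose closure is $(2+\varepsilon)$-sparse.
\end{thm}

The domain lies in a tube around the curve $t\mapsto(t,t^d,t^{d^2},0,\dots,0)$, and this tube becomes thin at infinity in two complex directions. A curve in dimension at least three misses its generic translates, and the tube is thin enough to do the same.

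The reader may compare this with the Fatou--Bieberbach domains of slow volume growth of Rosay and Rudin \cite{RR2}, where the domain itself is measured rather than its difference set. Two of our ingredients are classical. One is the confinement of a basin of attraction to a neighborhood of a line, which is familiar from H\'enon maps and from Sibony's regular automorphisms \cite{Sib}. The other is averaging over linear maps, as in the Minkowski--Hlawka theorem \cite{Hla}.

In dimension two a parabola does meet its generic translates, and we fall short of injectivity. The same idea gives the next best result.

\begin{thm}\label{thm:two}
There is a locally biholomorphic map $\C^2\to(\C^*)^2$ whose fibers have at most two points.
\end{thm}

Thus the original question of Rosay and Rudin in $\C^2$ is not settled here. Nor do we claim that the domains of Theorem \ref{thm:torus} are Runge in $(\C^*)^n$, or that $(\C^*)^n$ has the density property.

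\bigskip

The paper is arranged as follows. Section 2 contains the averaging criterion. In Section 3 we construct the tube and prove Theorem \ref{thm:sparse}. In Section 4 we combine the two to prove Theorems \ref{thm:torus} and \ref{thm:quotient}, give applications to hyperplane complements and homogeneous spaces, and prove Theorem \ref{thm:two}.

\section{A criterion for injectivity modulo a discrete subgroup}

Throughout the paper we use the norm $|v|=\max_j|v_j|$ on $\C^n$ and write $B_R=\{v\in\C^n:|v|\leq R\}$. We let $\vol$ denote Lebesgue measure, both on $\C^n$ and on the space $\C^{n\times n}$ of matrices. If $T\subset\C^n$ is closed, then $T-T$ is a countable union of compact sets and hence measurable.

\begin{defi}
Let $\alpha\geq 0$. A closed set $T\subset\C^n$ is $\alpha$-sparse if there is a constant $C$ such that
\[ \vol\big((T-T)\cap B_R\big)\leq CR^\alpha\qquad\text{for all } R\geq 1. \]
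\end{defi}

The goal of this section is the following criterion.

\begin{theorem}\label{theorem:criterion}
Let $T\subset\C^n$ be $\alpha$-sparse and let $\Lambda\subset\C^n$ be a discrete subgroup of rank $k<2n-\alpha$. Let $U\subset\GL$ be a non-empty open set. Then there are $L\in U$ and $t>0$ such that the quotient map $\C^n\to\C^n/\Lambda$ is injective on $(tL)^{-1}(T)$.
\end{theorem}

We first estimate how many matrices send a given vector into a given set.

\begin{lemma}\label{lemma:average}
Let $U\subset\C^{n\times n}$ be an open set of matrices whose entries have modulus at most $M$. For every Borel set $S\subset\C^n$ and every $v\in\C^n\setminus\{0\}$ we have
\[ \vol\{L\in U: Lv\in S\}\leq(\pi M^2)^{n(n-1)}\,|v|^{-2n}\,\vol\big(S\cap B_{nM|v|}\big). \]
\end{lemma}

\begin{proof}
Choose $j$ with $|v_j|=|v|$ and fix all columns of $L$ except the $j$-th one. As a function of the $j$-th column, $Lv$ is an affine bijection of $\C^n$ which multiplies volumes by $|v|^{2n}$. Moreover, $|Lv|\leq nM|v|$ for $L\in U$. Hence the $j$-th columns for which $L\in U$ and $Lv\in S$ form a set of volume at most $|v|^{-2n}\vol(S\cap B_{nM|v|})$. The other $n(n-1)$ entries range over discs of radius $M$, and the claim follows from Fubini's theorem.
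\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:criterion}]
After shrinking $U$ we may assume that the entries of its matrices are bounded by some $M$. The number of elements of $\Lambda$ in $B_R$ is $O(R^k)$ and $2n-\alpha>k$. Therefore
\[ \sigma:=\sum_{v\in\Lambda\setminus\{0\}}|v|^{\alpha-2n}<\infty. \]
Let $t$ be so large that $nMt|v|\geq 1$ for all $v\in\Lambda\setminus\{0\}$. We apply Lemma \ref{lemma:average} to $S=T-T$ and to the vectors $tv$. Since $T$ is $\alpha$-sparse, we get
\[ \vol\big\{L\in U: tLv\in T-T\text{ for some }v\in\Lambda\setminus\{0\}\big\}\leq C\sigma\,t^{\alpha-2n}, \]
where $C$ does not depend on $t$. The right-hand side tends to $0$ as $t\to\infty$. Hence for large $t$ there is $L\in U$ such that $T-T$ contains no point $tLv$ with $v\in\Lambda\setminus\{0\}$. This means that no two distinct points of $(tL)^{-1}(T)$ differ by an element of $\Lambda$.
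\end{proof}

\section{Sparse Fatou--Bieberbach domains}

In this section we prove Theorem \ref{thm:sparse}. For $w\in\C$ we put
\[ r(w)=\max(2,|w|). \]
For $n\geq 2$ we consider the following closed neighborhood of the first coordinate axis:
\[ \mathcal{N}=\{u\in\C^n: |u_j|\leq r(u_1)\text{ for } j=2,\dots,n\}. \]
The next lemma is well known, cf.\ \cite{RR,Sib}. We include the proof for completeness.

\begin{lemma}\label{lemma:basin}
For $n\geq 2$ there is an injective holomorphic map $\Psi\colon\C^n\to\C^n$ with Jacobian determinant $1$ and with $\Psi(\C^n)\subset\mathcal{N}$.
\end{lemma}

\begin{proof}
Define $H(u)=Au+Q(u)$, where
\[ Au=\tfrac12(u_n,u_1,\dots,u_{n-1}),\qquad Q(u)=(0,u_2^2,\dots,u_n^2). \]
The equation $H(u)=y$ is solved by $u_n=2y_1$ and $u_{j-1}=2(y_j-u_j^2)$ for $j=n,\dots,2$. So $H$ is a polynomial automorphism, and its Jacobian determinant is the constant $\det A$. Observe that $|Au|=|u|/2$ and $|Q(u)|\leq|u|^2$. In particular, $|H(u)|\leq\frac35|u|$ on $B_{1/10}$. Let $\Omega_0$ be the basin of attraction of the origin. It is the increasing union of the preimages of the interior of $B_{1/10}$ under the iterates $H^k$.

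The maps $\Theta_k=A^{-k}\circ H^k$ are injective with Jacobian determinant $1$. On $B_{1/10}$ they satisfy
\[ |\Theta_{k+1}(u)-\Theta_k(u)|=\big|A^{-k-1}Q(H^k(u))\big|\leq 2\left(\tfrac{18}{25}\right)^k|u|^2. \]
Since $\Theta_{k+l}=A^{-l}\circ\Theta_k\circ H^l$, they converge locally uniformly on $\Omega_0$. The limit $\Theta$ has Jacobian determinant $1$, and so it is injective by Hurwitz's theorem. We have $\Theta(0)=0$ and $\Theta\circ H=A\circ\Theta$. Hence $\Theta(\Omega_0)$ is a neighborhood of the origin which is invariant under $A^{-1}$, that is, $\Theta(\Omega_0)=\C^n$. We put $\Psi=\Theta^{-1}$.

It remains to show that $\Omega_0\subset\mathcal{N}$. Let $u\notin\mathcal{N}$. Then $m:=|u|>2$ and $m=|u_j|$ for some $j\geq 2$. The components of $H(u)$ satisfy
\[ |H_j(u)|\geq m^2-\tfrac m2>\tfrac32m,\qquad |H_1(u)|\leq\tfrac m2. \]
Thus $H(u)\notin\mathcal{N}$. By induction the orbit of $u$ stays outside $\mathcal{N}$, so it does not converge to the origin.
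\end{proof}

Now let $n\geq 3$ and fix an integer $d\geq n$. We bend $\mathcal{N}$ by the polynomial automorphism
\[ \Phi(u)=\big(u_1,\;u_2+u_1^d,\;u_3+(u_2+u_1^d)^d,\;u_4,\dots,u_n\big), \]
which has Jacobian determinant $1$. The image $T_d:=\Phi(\mathcal{N})$ is the closed set of all $x\in\C^n$ with
\begin{equation}\label{eq:tube}
|x_2-x_1^d|\leq r(x_1),\qquad |x_3-x_2^d|\leq r(x_1),\qquad |x_j|\leq r(x_1)\quad(j\geq 4).
\end{equation}
By Lemma \ref{lemma:basin} it contains the Fatou--Bieberbach domain $\Phi(\Psi(\C^n))$.

\medskip
\noindent\textbf{Convention:} In the rest of this section, $C$ denotes a positive constant which depends only on $n$ and $d$ and may change from line to line.
\medskip

\begin{prop}\label{prop:sparse}
The set $T_d$ is $\alpha$-sparse for $\alpha=2+2(n-1)/d$.
\end{prop}

The proof needs an elementary inequality for binary forms.

\begin{lemma}\label{lemma:forms}
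There is a finite set $E\subset\C$ such that
\[ \min_{c\in E}\big|a^d-b^d-c\,(a-b)^d\big|\leq C\,|a^d-\zeta b^d| \]
for all $a,b\in\C$ and all $d$-th roots of unity $\zeta$.
\end{lemma}

\begin{proof}
For $\zeta=1$ we take $c=0$. Let $\zeta\neq 1$ and put $s=\max(|a|,|b|)$. Among the $d$ solutions of $\eta^d=\zeta$ choose $\eta$ such that $|a-\eta b|$ is minimal. For any other solution $\eta'$ we have $|\eta-\eta'|\,|b|\leq 2|a-\eta'b|$ and $|a|\leq|a-\eta'b|+|b|$. Thus $s\leq C|a-\eta'b|$. Since $a^d-\zeta b^d$ is the product of all $d$ linear factors, we obtain
\[ |a-\eta b|\,s^{d-1}\leq C\,|a^d-\zeta b^d|. \]
Note that $\eta\neq 1$, and put $c=(\eta^d-1)/(\eta-1)^d$. The form $a^d-b^d-c(a-b)^d$ of degree $d$ vanishes on the line $a=\eta b$. It is therefore divisible by $a-\eta b$, and its modulus is at most $C|a-\eta b|\,s^{d-1}$. Only finitely many numbers $c$ occur in this way, which proves the lemma.
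\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
Fix $K\geq 2$, depending only on $d$, so large that
\begin{equation}\label{eq:K}
|1+y+\dots+y^{d-1}|\geq 1\qquad\text{whenever } |y-1|\leq 2K^{-d}.
\end{equation}
Let $R\geq 1$, let $p,q\in T_d$, and assume that $v=p-q$ lies in $B_R$. Put
\[ s=\max(2,|p_1|,|q_1|). \]
Then $r(p_1)\leq s$ and $r(q_1)\leq s$, so \eqref{eq:tube} gives
\begin{align}
|v_j|&\leq 2s\qquad\text{for } j\neq 2,3,\label{eq:vj}\\
|v_2-(p_1^d-q_1^d)|&\leq 2s,\label{eq:v2}\\
|p_2^d-q_2^d|&\leq|v_3|+2s\leq R+2s.\label{eq:v3}
\end{align}
We distinguish two cases.

\smallskip
\textit{Case 1: $s\leq KR^{1/d}$.} By \eqref{eq:v3} we have
\[ \prod_{\zeta^d=1}|p_2-\zeta q_2|=|p_2^d-q_2^d|\leq CR. \]
Hence $|p_2-\zeta q_2|\leq CR^{1/d}$ for some $d$-th root of unity $\zeta$. The first inequality in \eqref{eq:tube} then implies
\[ |p_1^d-\zeta q_1^d|\leq CR^{1/d}+2s\leq CR^{1/d}. \]
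We apply Lemma \ref{lemma:forms} with $a=p_1$ and $b=q_1$, so that $a-b=v_1$. Together with \eqref{eq:vj} and \eqref{eq:v2} this shows that
\[ |v_j|\leq CR^{1/d}\quad(j\neq 2,3),\qquad \min_{c\in E}|v_2-c\,v_1^d|\leq CR^{1/d},\qquad |v_3|\leq R. \]
For fixed $v_1$, the coordinate $v_2$ is confined to $\#E$ discs of radius $CR^{1/d}$. By Fubini's theorem, the set described by these inequalities has volume at most $CR^{2+2(n-1)/d}$.

\smallskip
\textit{Case 2: $s>KR^{1/d}$.} Here $s>2$. The estimates below do not change when $v$ is replaced by $-v$, so we may assume that $|p_1|=s$. Then
\[ |p_2|\geq s^d-s\geq\tfrac12s^d,\qquad |v_2|\leq R\leq K^{-d}s^d\leq 2K^{-d}|p_2|. \]
Thus \eqref{eq:K} applies to $y=q_2/p_2$ and gives $|p_2^d-q_2^d|\geq|v_2|\,|p_2|^{d-1}$. On the other hand, the right-hand side of \eqref{eq:v3} is at most $Cs^d$. It follows that
\[ |v_2|\leq Cs^{d-d(d-1)}=Cs^{-d(d-2)}. \]
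Let $m\geq 1$ be the integer with $2^m\leq s<2^{m+1}$. By \eqref{eq:vj}, the vector $v$ lies in the polydisc
\[ |v_j|\leq 2^{m+2}\quad(j\neq 2,3),\qquad |v_2|\leq C\,2^{-md(d-2)},\qquad |v_3|\leq R. \]
Its volume is at most $CR^2\,4^{m(n-2-d(d-2))}$. Since $d\geq n\geq 3$, we have $d(d-2)>n-2$. So the sum of these volumes over all $m\geq 1$ is at most $CR^2$.

\smallskip
Adding the two contributions, we get $\vol((T_d-T_d)\cap B_R)\leq CR^{2+2(n-1)/d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Choose $d\geq n$ with $2(n-1)/d\leq\varepsilon$. The closure of the Fatou--Bieberbach domain $\Phi(\Psi(\C^n))$ is contained in $T_d$, which is $(2+\varepsilon)$-sparse by Proposition \ref{prop:sparse}.
\end{proof}

For the statement about the closure in Theorem \ref{thm:torus} we record that $T_d$ goes to infinity in the direction of the third coordinate axis.

\begin{lemma}\label{lemma:direction}
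Every $x\in T_d$ satisfies $|x_j|\leq C(1+|x_3|)^{1/d}$ for all $j\neq 3$.
\end{lemma}

\begin{proof}
If $|x_1|\leq 2$, then all coordinates of $x$ are bounded by \eqref{eq:tube}. If $s:=|x_1|>2$, then
\[ |x_2|\geq s^d-s\geq s,\qquad |x_3|\geq|x_2|^d-s\geq\tfrac12|x_2|^d. \]
Hence $|x_j|\leq|x_2|\leq(2|x_3|)^{1/d}$ for all $j\neq 3$.
\end{proof}

\section{Applications}

\subsection{Quotients of $\C^n$}

From now on we take $d=2n-1$. Then $T_d$ is $\alpha$-sparse for some $\alpha<3$.

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
The rank of $\Lambda$ is at most $2n-3<2n-\alpha$. By Theorem \ref{theorem:criterion} there is $M\in\GL$ such that the quotient map $\pi\colon\C^n\to\C^n/\Lambda$ is injective on $M(T_d)$. The map $\Phi\circ\Psi$ is injective and takes values in $T_d$. Therefore
\[ \pi\circ M\circ\Phi\circ\Psi\colon\C^n\to\C^n/\Lambda \]
is an injective locally biholomorphic map, and its image is a Fatou--Bieberbach domain.
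\end{proof}

The theorem applies for instance to $A\times\C^2$, where $A$ is a compact complex torus of positive dimension. It also applies to every semi-abelian variety whose toric part has dimension at least three.

If $\Lambda$ has rank $2n$, then $\C^n/\Lambda$ has finite volume. The Jacobian determinant of an injective holomorphic map $\C^n\to\C^n/\Lambda$ would then be a non-zero square-integrable entire function, which is impossible. We leave open the ranks $2n-2$ and $2n-1$.

\subsection{The torus}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $e_3$ be the third standard basis vector. Let $U$ be the set of all $L\in\GL$ such that $0$ is an interior point of the convex hull in $\C$ of the $n$ coordinates of $L^{-1}e_3$. This set is open, and it is non-empty because $n\geq 3$.

The group $\Lambda=2\pi i\Z^n$ has rank $n\leq 2n-3<2n-\alpha$. By Theorem \ref{theorem:criterion} there are $L\in U$ and $t>0$ such that, with $M=(tL)^{-1}$, the map
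\[ G\colon\C^n\to(\C^*)^n,\qquad G(x)=\big(e^{(Mx)_1},\dots,e^{(Mx)_n}\big), \]
is injective on $T_d$. Hence $F=G\circ\Phi\circ\Psi$ is injective. Since $\Phi$ and $\Psi$ have Jacobian determinant $1$, we have $F^*\omega=\det M\,dz_1\wedge\dots\wedge dz_n$. A linear change of coordinates in the source makes the constant equal to $1$.

It remains to consider the closure. Put $\xi=Me_3$. By the definition of $U$ there is $c>0$ such that $\max_j\Re(\lambda\xi_j)\geq c|\lambda|$ for all $\lambda\in\C$. By Lemma \ref{lemma:direction} there is a constant $C'$ such that
\[ \log|G(x)|=\max_j\Re(Mx)_j\geq c\,|x_3|-C'(1+|x_3|)^{1/d}\qquad\text{for } x\in T_d. \]
The same lemma shows that $|x_3|\to\infty$ when $x\to\infty$ in $T_d$. Thus $G|_{T_d}$ is proper as a map into $\C^n$. So $G(T_d)$ is a closed subset of $\C^n$. It contains $F(\C^n)$ and is contained in $(\C^*)^n$, which finishes the proof.
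\end{proof}

It is a well-known question, closely related to the density property, whether all holomorphic automorphisms of $(\C^*)^n$ preserve $\omega$ up to sign, see \cite{FK}. For injective self-maps the answer is negative.

\begin{cor}
For $n\geq 3$ there is an injective holomorphic map $F\colon(\C^*)^n\to(\C^*)^n$ with $F^*\omega=z_1\cdots z_n\,\omega$.
\end{cor}

\begin{proof}
Restrict the map of Theorem \ref{thm:torus} to $(\C^*)^n\subset\C^n$.
\end{proof}

\subsection{Complements of hyperplanes}

\begin{cor}\label{cor:hyperplanes}
Let $n\geq 3$ and let $H_j=\{\ell_j=0\}$, $j=1,\dots,k$, be distinct hyperplanes in $\PP^n$. Then $\PP^n\setminus(H_1\cup\dots\cup H_k)$ contains a Fatou--Bieberbach domain if and only if the linear forms $\ell_1,\dots,\ell_k$ are linearly independent.
\end{cor}

\begin{proof}
Independent forms can be completed to a system of homogeneous coordinates. The complement then contains a copy of $(\C^*)^n$, and Theorem \ref{thm:torus} applies.

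The converse is a classical consequence of Borel's theorem \cite{Borel}: if finitely many zero-free entire functions on $\C$ sum to zero, then two of them have constant ratio. Suppose that $\sum_{j\in J}c_j\ell_j=0$, where $J\neq\emptyset$ and all $c_j\neq 0$. Let $F$ be a holomorphic map from $\C^n$ to the complement. The functions $g_j=c_j(\ell_j/\ell_1)\circ F$, $j\in J$, are zero-free and sum to zero. We apply Borel's theorem on each line through the origin. It follows that the finitely many analytic sets
\[ \{z\in\C^n: g_i(z)/g_j(z)=g_i(0)/g_j(0)\},\qquad i,j\in J,\quad i\neq j, \]
cover $\C^n$. Hence one of them equals $\C^n$. Then $F(\C^n)$ lies in a hyperplane, so it is not open.
\end{proof}

\subsection{Homogeneous spaces}

In dimension at least three, Theorem \ref{thm:torus} supplies the one case which the density property had left open.

\begin{cor}
Let $X$ be a connected affine homogeneous space of a complex linear algebraic group, with $\dim X\geq 3$. Then every point of $X$ lies in a Fatou--Bieberbach domain.
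\end{cor}

\begin{proof}
Kaliman and Kutzschebauch \cite{KK} proved that a connected affine homogeneous space has the density property if it is isomorphic neither to $\C$ nor to a torus. In a Stein manifold with the density property, every point lies in a Fatou--Bieberbach domain \cite{Var2}. If $X$ is a torus, we translate the domain of Theorem \ref{thm:torus}.
\end{proof}

\subsection{The two-dimensional case}

Here we use a tube around the parabola, and the lattice can be given explicitly.

\begin{proof}[Proof of Theorem \ref{thm:two}]
We compose the map $\Psi$ of Lemma \ref{lemma:basin} with $(u_1,u_2)\mapsto(u_1,u_2+u_1^2)$. This gives an injective holomorphic map from $\C^2$ into
\[ T=\{x\in\C^2: |x_2-x_1^2|\leq r(x_1)\}. \]
Consider the covering map
\[ G\colon\C^2\to(\C^*)^2,\qquad G(x)=\big(e^{\pi i(x_1+x_2)/9},\,e^{\pi(x_1-x_2)/9}\big). \]
It is a homomorphism with kernel $\{9(m,\overline m): m\in\Z[i]\}$. It suffices to show that no fiber of $G$ contains three points of $T$.

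Assume that $p,q,q'\in T$ are distinct and have the same image. Their first coordinates have mutual distances at least $9$. We label the points so that $s:=|p_1|$ is the largest of $|p_1|$, $|q_1|$ and $|q_1'|$. Then $s>2$. Since $|p_2-q_2|=|p_1-q_1|\leq 2s$, the definition of $T$ gives
\[ |p_1-q_1|\,|p_1+q_1|=|p_1^2-q_1^2|\leq|p_2-q_2|+2s\leq 4s. \]
The two factors on the left have sum at least $2s$. So the larger one is at least $s$, and the smaller one is at most $4$. As $|p_1-q_1|\geq 9$, we conclude that $|p_1+q_1|\leq 4$. In the same way $|p_1+q_1'|\leq 4$. Hence $|q_1-q_1'|\leq 8$, which is a contradiction.
\end{proof}

\end{document}
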